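# The length of the shortest closed geodesic in a conformal class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the shortest closed geodesic on a closed Riemannian $n$-manifold has length at most $C\operatorname{vol}^{1/n}$, where $C$ depends only on the conformal class of the metric. We also prove Gromov's conjectured scalar curvature bound in every conformal class, and with a dimensional constant for all locally conformally flat manifolds. The proofs rest on a filling argument which produces closed geodesics rather than geodesic nets.

*Keywords:* closed geodesics; conformal metrics; scalar curvature; filling radius. *MSC:* 53C22, 53C23.

## 1. Introduction

Write $L(M)$ for the length of the shortest non-constant closed geodesic on a closed Riemannian manifold $M^n$. A question of Gromov [Gr] asks whether $L(M)\le c(n)\operatorname{vol}(M)^{1/n}$, and there is a companion question for the diameter. Gromov proved the volume bound for essential manifolds. On the 2-sphere both bounds are due to Croke [Cr]. The constant in the diameter bound was lowered to $4$ in [NR1, Sa1], and to $3$ in non-negative curvature by Adelstein and Vargas Pallete [AVP].

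Much less is known for simply connected manifolds of dimension $n\ge3$. The volume bound holds for convex hypersurfaces [Tr, Cr], and the other general estimates need curvature bounds or similar local control (see [LMR] for an account). Without such hypotheses, the existing methods yield a short geodesic loop [Sa2] or a short stationary geodesic net [Ro1].

By uniformization, Croke's area bound is a statement about one conformal class. In this form we extend it to every manifold.

**Theorem 1.1.** *Let $(N,g_0)$ be closed of dimension $n\ge3$. There is a constant $C=C(N,g_0)$ such that every metric $g$ conformal to $g_0$ satisfies*
$$L(N,g)\le C\operatorname{vol}(N,g)^{1/n}.$$
*In particular $L\le c(n)\operatorname{vol}^{1/n}$ for every conformally flat metric on $S^n$.*

The conformal factor is arbitrary, so curvature, diameter and injectivity radius are all uncontrolled. The content of the theorem is the simply connected case, since otherwise a classical averaging argument suffices. Analogous conformal bounds were proved for Laplace eigenvalues by Korevaar [Ko] and for minimal hypersurfaces by Glynn-Adey and Liokumovich [GL].

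Gromov has also conjectured that a positive lower bound on scalar curvature bounds $L(M)$. Liokumovich, Maximo and Rotman [LMR] proved this for $n=3$. In higher dimensions a bound is known under the stronger assumption of positive Ricci curvature [Ro2, Ra]. We prove the following two cases in all dimensions.

**Theorem 1.2.** *Let $(N,g_0)$ be closed of dimension $n\ge3$. There is a constant $C=C(N,g_0)$ such that $L(N,g)\le C$ for every metric $g$ conformal to $g_0$ with $\operatorname{Scal}_g\ge1$.*

**Theorem 1.3.** *Every closed locally conformally flat manifold of dimension $n\geq 3$ with $\operatorname{Scal}\ge1$ has $L(M)\le c(n)$.*

These do not follow from Theorem 1.1, because such metrics can have arbitrarily large volume.

A filling argument tries to extend a map over a complex one skeleton at a time. The difficulty starts with the 3-simplices, whose edges can get stuck on a stationary net when shortened. In [AVP] positive curvature is used to move past such a net. We avoid shortening nets altogether. If there is no short closed geodesic, each short closed curve flows to a point that does not depend on its base point. This defines a trace on an algebra of paths, and an identity from cyclic homology then fills all the higher simplices by real chains. The method gives the following result for arbitrary metrics.

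**Theorem 1.4.** *Let $M^n$ be closed and orientable, and let $R\ge r>6\operatorname{FillRad}(M)$. Suppose that every loop of length at most $r$ contracts, with its base point fixed, through loops of length at most $R$. Then $L(M)\le 2(n+1)R$.*

Nabutovsky and Rotman [NR2] obtained estimates under a hypothesis of this kind at the scale of the diameter. Theorem 1.4 needs it only at the scale of the filling radius, which is at most $c(n)\operatorname{vol}^{1/n}$ by [Gr]. We do not remove this hypothesis, and so we do not settle Gromov's questions for arbitrary metrics.

The algebraic identity is a quantitative form of Goodwillie's theorem [Go] that periodic cyclic homology is unchanged by nilpotent extensions; see also [CQ]. Frauenfelder and Pajitnov [FP] have applied Goodwillie's work to periodic orbits in a qualitative way.

Section 2 contains the filling argument and the proof of Theorem 1.4. Section 3 bounds $L$ by a Morrey norm of the conformal factor, which gives Theorem 1.1. Section 4 estimates this norm from the scalar curvature and proves Theorems 1.2 and 1.3. The algebraic identity is proved in the Appendix.

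## 2. Proof that $L(M)\le 2(n+1)R$

Manifolds are connected and homology has real coefficients. Paths are of class $H^1$, and homotopies of paths fix the endpoints. By inscribing geodesic polygons, a continuous homotopy can be made continuous in the $H^1$ topology without increasing its maximal length. We always assume that this has been done.

**Definition 2.1.** Let $K$ be a finite simplicial complex and $S\ge 2a>0$. A map $G$ from the 1-skeleton of $K$ to a Riemannian manifold is *$(a,S)$-short* if

1. each edge $uv$ is sent to a path $\gamma_{uv}$ of length at most $a$;
2. for each 2-simplex $uvw$, with its vertices in any order, $\gamma_{uw}$ is homotopic to $\gamma_{uv}\gamma_{vw}$ through paths of length at most $S$.

A *$\delta$-fine extension* of $G$ over a subcomplex $K_0$ is a continuous map $\varphi$ on $K_0$ which agrees with $G$ on its 1-skeleton, sends edges to paths of length at most $\delta$, and sends simplices to sets of diameter at most $\delta$.

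The next theorem says that, in the absence of short closed geodesics, a short map behaves in homology as if it were defined on all of $K$.

**Theorem 2.2.** *Let $\hat M$ be a Riemannian cover, possibly trivial, of a closed manifold $M$. Let $k\ge1$ and $S\ge2a>0$, and suppose that*
$$L(M)>\ell:=(k+1)S+(2k+1)a.$$
*Then there is $\delta>0$ with the following property. If $G$ is an $(a,S)$-short map from the 1-skeleton of any finite complex $K$ to $\hat M$, and $\varphi$ is a $\delta$-fine extension over $K_0$, then $\varphi_*$ vanishes on the kernel of $H_k(K_0)\to H_k(K)$.*

The proof uses one geometric lemma and one algebraic lemma.

**Lemma 2.3.** *If $L(M)>\ell$, there is a continuous map $c$ from the closed curves in $\hat M$ of length at most $\ell$ to $\hat M$ such that:*

1. *$c(\gamma)$ is unchanged by orientation preserving reparametrization of $\gamma$, including change of base point;*
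2. *$d(c(\gamma),\gamma(0))\to0$ uniformly as the length of $\gamma$ tends to $0$.*

*Proof.* First parametrize $\gamma\colon\mathbb R/\mathbb Z\to\hat M$ with constant speed. This operation is continuous in $H^1$ [An]: along a convergent sequence the reparametrized curves converge uniformly and their energies converge. The energy $\int|\gamma'|^2$ is now at most $\ell^2$.

The energy on the free loop space of $M$ satisfies the Palais–Smale condition, and its negative gradient flow commutes with rotations of the circle [Kl]. There are no critical values in $(0,\ell^2]$. Hence, for any $\varepsilon>0$, there is a time $t_0$ at which all loops of energy at most $\ell^2$ have flowed to energy at most $\varepsilon$. The flow lifts to loops in $\hat M$. Fix a small $\varepsilon$, and let $c(\gamma)$ be the Riemannian center of mass of the loop at time $t_0$.

Property (1) is clear. For (2), the flow moves a loop of energy $\mathcal E$ by $H^1$-distance at most $\sqrt{t_0\mathcal E}$, and the resulting loop has length at most $\sqrt{\mathcal E}$. ∎

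Let $U$ be the free associative real algebra on four letters $e,h,de,dh$. For a word in these letters:

- its *form degree* counts the letters $de,dh$;
- its *chain degree* counts the letters $h,dh$;
- its *weight* counts $e,de$ once and $h,dh$ twice.

The parity of a word is that of the sum of its two degrees. Define odd derivations $d$ and $\partial$ by
$$d(e)=de,\qquad d(h)=dh,\qquad d(de)=d(dh)=0,$$
$$\partial e=\partial(de)=0,\qquad \partial h=e^2-e,\qquad \partial(dh)=-d(e^2-e).$$
Then $d^2=\partial^2=d\partial+\partial d=0$. Both derivations descend to the quotient $U_\natural$ of $U$ by the linear span of the graded commutators.

**Lemma 2.4.** *For each $k\geq1$ there are $\omega_0,\dots,\omega_{k+1}\in U_\natural$ such that:*

1. *$\omega_q$ is a combination of words of form degree $q$, chain degree $q$ and weight at most $4k+3$;*
2. *$\omega_0=P(e)$ for a polynomial with $P(0)=0$ and $P(1)=1$;*
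3. *$d\omega_q=\partial\omega_{q+1}$ for $0\le q\le k$.*

This is proved in the Appendix.

*Proof of Theorem 2.2.* We build a chain map $\Phi$ from simplicial chains of $K$ to singular chains of $\hat M$ in degrees at most $k+1$, and then compare it with $\varphi$.

**Paths.** Let $\gamma_{vv}$ be the constant path at $G(v)$. For each ordered triple $(u,v,w)$ of vertices of a simplex, with repetitions allowed, choose a homotopy from $\gamma_{uw}$ to $\gamma_{uv}\gamma_{vw}$ through paths of length at most $S$. When a vertex is repeated, length $2a$ suffices. For triples in a simplex of $K_0$, use linear interpolation in normal coordinates. For small $\delta$ this has length at most $3\delta\le S$.

Introduce a letter $e_{uv}$ of degree $0$ and weight $1$ for each path, running from $u$ to $v$. Introduce a letter $h_{uvw}$ of degree $1$ and weight $2$ for each homotopy, running from $u$ to $w$. Let $A$ have as basis the non-empty words in which each letter starts where the previous one ends. The product is concatenation when this is possible, and zero otherwise. The rule
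$$\partial e_{uv}=0,\qquad\partial h_{uvw}=e_{uv}e_{vw}-e_{uw}$$
makes $A$ a differential graded algebra.

**The trace.** Consider words of weight at most $4k+3$ and degree $q\le k+1$. If such a word ends where it starts, it describes a family of closed curves parametrized by $[0,1]^q$, with one parameter for each homotopy. These curves have length at most
$$qS+(4k+3-2q)a\le\ell.$$
Applying $c$ gives a map $[0,1]^q\to\hat M$. Let $\tau$ of the word be the singular chain obtained from the standard signed triangulation of the cube into $q!$ simplices. Put $\tau=0$ on words that do not close up.

This triangulation is compatible with taking faces, and it is alternating under permutations of the coordinates. Lemma 2.3(1) therefore gives, in the stated range of weights and degrees,
$$\tau\partial=\partial\tau,\qquad \tau(xy)=(-1)^{|x||y|}\tau(yx).\tag{1}$$

**The chain map.** Let $\sigma$ be a simplex of $K$ with barycentric coordinates $t_v$. In the graded tensor product $\Omega^*(\sigma)\otimes A$ set
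$$e_\sigma=\sum_{u,v\in\sigma}t_v\,e_{uv},\qquad h_\sigma=\sum_{u,v,w\in\sigma}t_vt_w\,h_{uvw}.$$
Since $\sum t_v=1$, we have $\partial h_\sigma=e_\sigma^2-e_\sigma$. Thus substituting $e_\sigma,h_\sigma$ and their exterior derivatives for the letters of $U$ commutes with $d$ and $\partial$. It also preserves weight.

Substitute into $\omega_q$ and apply $\tau$. By (1), the result is a well defined $q$-form $\omega_q^\sigma$ on $\sigma$ with values in singular $q$-chains, and $d\omega_q^\sigma=\partial\omega_{q+1}^\sigma$.

These forms are compatible with restriction to faces. Indeed, a closed word involving the vertex $u$ has a letter whose middle or last index is $u$. The coefficient of that letter, and its exterior derivative, restrict to zero on the face $t_u=0$.

For an oriented $q$-simplex put
$$\Phi(\sigma)=(-1)^{q(q+1)/2}\int_\sigma\omega_q^\sigma .$$
Stokes' theorem gives $\partial\Phi=\Phi\partial$. The sign accounts for moving $\partial$ past a form. Since $P(1)=1$, we have $\Phi(v)=G(v)$ for every vertex $v$.

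**Comparison on $K_0$.** Order the vertices, so that $\varphi$ defines a chain map $\varphi_\#$. Let $\eta=\operatorname{inj}(M)/(k+2)$. For a simplex $\sigma$ of $K_0$, every curve used in $\Phi(\sigma)$ starts at the image of a vertex of $\sigma$ and has length at most $2(4k+3)\delta$. By Lemma 2.3(2) we can choose $\delta$, independently of $K$ and $G$, so that $\Phi(\sigma)$ and $\varphi(\sigma)$ lie within $\eta$ of $G(v)$ for every vertex $v$ of $\sigma$.

Now construct chains $D\sigma$ by induction on $q=\dim\sigma\le k$, with
$$\partial D\sigma=\Phi\sigma-\varphi_\#\sigma-D\partial\sigma,$$
supported in the closed ball of radius $(q+1)\eta$ about the image of the first vertex of $\sigma$. Take $D=0$ on vertices. For $q\ge1$ the right hand side is a cycle in this ball, which is contractible, so $D\sigma$ exists.

If a $k$-cycle $z$ of $K_0$ equals $\partial y$ in $K$, it follows that $\varphi_\#z$ is homologous to $\Phi z=\partial\Phi y$. ∎

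*Proof of Theorem 1.4.* Put $a=r/3$ and $S=R+a$. Then
$$(n+1)S+(2n+1)a=(n+1)R+(3n+2)a\le2(n+1)R.$$
Suppose that $L(M)>2(n+1)R$. Take $\delta\le a$ from Theorem 2.2, with $k=n$ and $\hat M=M$.

Choose $b$ with $\operatorname{FillRad}(M)<b<a/2$. By definition of the filling radius, the fundamental cycle of a smooth triangulation of $M$ bounds a singular chain in the $b$-neighborhood of $M\subset L^\infty(M)$. Subdivide barycentrically until the simplices of this chain have diameter less than $a-2b$, and the subdivided triangulation $K_0$ of $M$ has edge lengths and simplex diameters at most $\delta$.

Move each vertex of the chain to a nearest point of $M$. Let $K$ be the complex on these finitely many points whose simplices are the subsets of diameter at most $a$. Then $K_0\subset K$, and the fundamental cycle of $K_0$ bounds in $K$.

Let $G$ be the identity on the edges of $K_0$, and send the other edges to minimizing geodesics. For a triangle $uvw$, the loop $\gamma_{uv}\gamma_{vw}\gamma_{wu}$ has length at most $r$. Deform $\gamma_{uv}\gamma_{vw}$ to $(\gamma_{uv}\gamma_{vw}\gamma_{wu})\gamma_{uw}$ and then contract this loop. This shows that $G$ is $(a,S)$-short. The identity of $M$ is a $\delta$-fine extension, so Theorem 2.2 gives $[M]=0$, a contradiction. ∎

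## 3. Conformal metrics on closed manifolds

Conformal metrics need not satisfy the hypothesis of Theorem 1.4 with a controlled $R$. However, Theorem 2.2 only requires the triangles of one complex to be short, and we are free to choose where they lie. We prove a statement about maps, and allow a singular set for use in Section 4. Below, $|df|$ denotes the operator norm.

**Theorem 3.1.** *Let $(N,g_0)$ be closed and simply connected of dimension $n\ge3$, and let $p>2$. There is a constant $C=C(N,g_0,p)$ with the following property.*

*Let $Z\subset N$ be a closed set, possibly empty, of Hausdorff dimension less than $n-2$, and put $\Omega=N\setminus Z$. Let $f\colon\Omega\to\hat M$ be a smooth map to a Riemannian cover of a closed manifold $M$. Suppose that, for some $E>0$,*
$$\int_{B(x,r)\cap\Omega}|df|^p\le E^p\,r^{n-p}\qquad\text{for all }x\in N,\ 0<r\le1.\tag{2}$$
*If $f_*\colon H_k(\Omega)\to H_k(\hat M)$ is non-zero for some $k\ge1$, then $L(M)\le CE$.*

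For example, if $n\ge3$ and $f$ is a homologically non-trivial map from $S^n$ to a closed manifold $M$ of any dimension, then $L(M)\le c(n)\|df\|_{L^n}$.

The assumption $p>2$ enters through the next lemma. Contracting a disc by repeated subdivision is a known device; compare [LNR].

**Lemma 3.2.** *Let $p>2$ and $\varepsilon>0$, and let $G$ be a Lipschitz map from $[0,1]^2$ to a Riemannian manifold. The images of the two boundary arcs from $(0,0)$ to $(1,1)$ are homotopic through paths of length at most*
$$\operatorname{length}(G|_{\partial[0,1]^2})+C_p\|dG\|_{L^p}+\varepsilon.$$

*Proof.* Cut a rectangle $Q$ with sides $s\ge s'$ along a segment parallel to its shorter side, placed in the middle third of its longer side. By Fubini's theorem and Hölder's inequality, the cut can be chosen so that its image has length at most
$$\frac3s\int_Q|dG|\le3s^{1-2/p}\|dG\|_{L^p}.$$
Start with the unit square and repeat this for a large number of generations. Every two generations the longer side is multiplied by at most $2/3$. Since $p>2$, any collection of cuts with at most one from each generation has total image length at most $C_p\|dG\|_{L^p}$.

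We push the lower right boundary arc of each rectangle to its upper left arc recursively. First push across the right (or lower) piece, and then across the other piece. In the last generation use a linear homotopy.

At each moment the whole path is monotone in both coordinates, so it traverses no segment twice. Outside one rectangle of the last generation, it lies on the boundaries of the ancestors of that rectangle. These boundaries are contained in the boundary of the square together with one cut from each generation. The part inside the last rectangle has image length less than $\varepsilon$ once there are enough generations, because $G$ is Lipschitz. ∎

*Proof of Theorem 3.1.* Throughout, constants depend only on $(N,g_0,p)$.

Embed $N$ in some $\mathbb R^m$, and write $N_s$ for its open $s$-neighborhood. After dilating the embedding, the nearest point projection $\pi$ is a smooth bundle projection on the closure of $N_4$. Balls in this proof are Euclidean. The set $Z'=\pi^{-1}(Z)$ has dimension less than $m-2$, and $F=f\circ\pi$ is smooth away from $Z'$. By (2) and the coarea formula,
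$$\int_{B(x,r)}|dF|^p\le CE^pr^{m-p}\qquad\text{for }x\in N_2,\ 0<r\le1.\tag{3}$$

**The complex.** For $j\ge0$ fix a maximal $2^{-j}$-separated subset $Y_j$ of $N$. Given $J\ge1$, form the cone obtained from $N\times[-1,J]$ by collapsing $N\times\{-1\}$. Cover it by $V_*=N\times[-1,0)$ and the sets
$$V_{(y,j)}=\{(x,t): |x-y|<2^{-j},\ |t-j|<1\},\qquad y\in Y_j,\quad 0\le j\le J.$$
Let $K$ be the nerve of this cover.

Give the vertex $v=(y,j)$ the level $j$ and the scale $r_v=2^{-j}$, and put $r_*=1$. For a simplex $\sigma$, let $r_\sigma$ be the largest scale of its vertices. Scales of adjacent vertices differ by a factor of at most $2$, and $*$ is adjacent only to vertices of level $0$. By a packing estimate, each vertex has a number of neighbors bounded independently of $J$.

Define a map $\Psi$ from the 2-skeleton of $K$ to $N_1$ as follows. Send $(y,j)$ to $y$, and extend affinely over the simplices not containing $*$. The simplices containing $*$ do not depend on $J$. Since $N_1$ is simply connected, we can fix a Lipschitz extension over those of dimension at most $2$.

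**Placing the 2-skeleton.** We move the skeleton to a generic position, as in the theory of Sobolev maps [Wh], but at all scales at once. Let $\xi_v$ be independent random vectors, uniform in the unit ball of $\mathbb R^m$. In barycentric coordinates set
$$\Psi_\xi=\Psi+\sum_v t_vr_v\xi_v .$$
On an edge or triangle $\sigma$, this map is $Cr_\sigma$-Lipschitz.

Each point $z\in\sigma$ has some coordinate $t_v\ge1/3$. Conditioned on all the vectors other than $\xi_v$, the point $\Psi_\xi(z)$ is uniform in a ball centered in $N_2$, with radius between $r_\sigma/6$ and $r_\sigma$. This has two consequences.

First, $\Psi_\xi(\sigma)$ almost surely misses $Z'$. For $s\le r_\sigma$, cover $\sigma$ by at most $C(r_\sigma/s)^2$ pieces whose images have diameter at most $s$. It follows that $\Psi_\xi(\sigma)$ meets a given ball of radius $s$ with probability at most $C(s/r_\sigma)^{m-2}$. The claim follows because $Z'$ has zero $(m-2)$-dimensional measure. In particular $G=F\circ\Psi_\xi$ is almost surely defined and Lipschitz.

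Second, (3) shows that $|dF|^p(\Psi_\xi(z))$ has expectation at most $CE^pr_\sigma^{-p}$. Hence
$$\mathbb E\int_\sigma|dG|^p\le C_0E^p,$$
where $\sigma$ carries the metric of a regular simplex with unit edges.

Choose $\Delta$, independent of $J$, such that each edge or triangle shares a vertex with at most $\Delta$ others. Call $\sigma$ *bad* if $\int_\sigma|dG|^p>4\Delta C_0E^p$. This event has probability at most $1/(4\Delta)$, and it depends only on the vectors at the vertices of $\sigma$.

The Lovász local lemma [EL] states that finitely many events of probability at most $1/(4\Delta)$, each mutually independent of all but at most $\Delta$ of the others, can be avoided simultaneously with positive probability. We may therefore fix $\xi$ so that $Z'$ is missed and no simplex is bad.

Hölder's inequality now bounds the lengths of the edges. Each triangle is bi-Lipschitz to a square, with any two chosen vertices corresponding to opposite corners, so Lemma 3.2 applies to it. Thus $G$ is $(C_1E,C_2E)$-short, with constants $C_2\ge2C_1$ independent of $J$.

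**Conclusion.** Suppose that
$$L(M)>\big((n+1)C_2+(2n+1)C_1\big)E.$$
Let $\alpha\in H_k(\Omega)$ with $1\le k\le n$. We show that $f_*\alpha=0$. Take $\delta$ from Theorem 2.2, and choose a compact set $Q\subset\Omega$ carrying $\alpha$.

Let $K_0$ be spanned by the vertices $(y,J)$ for which $B(y,2^{-J})$ meets $Q$. Extend $\Psi_\xi$ affinely over $K_0$ and put $\varphi=F\circ\Psi_\xi$. The map $F$ is Lipschitz on a fixed neighborhood of $Q$. So for large $J$ the map $\varphi$ is defined, and it is a $\delta$-fine extension of $G$.

A partition of unity subordinate to our cover maps the cone to $K$. Its restriction to $Q\times\{J\}$ is a map $\psi\colon Q\to K_0$ which is null-homotopic in $K$. Theorem 2.2 gives $\varphi_*\psi_*\alpha=0$. Finally, $\Psi_\xi\circ\psi$ moves points by at most $2^{1-J}$. Hence $\varphi\circ\psi$ is homotopic to $f|_Q$ for large $J$, and $f_*\alpha=0$. ∎

**Corollary 3.3.** *Let $(N,g_0)$ be any closed manifold of dimension $n\ge3$, and let $p>2$. If $g=\rho^2g_0$ and*
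$$\int_{B(x,r)}\rho^p\,d\mathrm{vol}_{g_0}\le E^pr^{n-p}$$
*for all $g_0$-balls of radius $r\le1$, then $L(N,g)\le C(N,g_0,p)E$.*

*Proof.* Let $f\colon(N,g_0)\to(N,g)$ be the identity, so that $|df|=\rho$. If $N$ is simply connected, apply Theorem 3.1 with $k=n$.

Otherwise fix a smooth non-contractible loop $\beta$ in $N\subset\mathbb R^m$. Inequality (3) did not use simple connectivity. With $r=1$ it shows that the loops $\pi(\beta+\xi)$, $|\xi|\le1$, have average $g$-length at most $CE$. The shortest loop freely homotopic to $\beta$ is the required geodesic. ∎

*Proof of Theorem 1.1.* Apply Corollary 3.3 with $p=n>2$ and $E=\operatorname{vol}(N,g)^{1/n}$. For the last assertion, Kuiper's theorem says that every conformally flat metric on $S^n$ is isometric to a conformal multiple of the round metric. ∎

## 4. Metrics of positive scalar curvature

We now show that a positive lower bound on scalar curvature gives the hypothesis of Corollary 3.3 with
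$$p=\frac{n+2}{2}>2.$$

**Lemma 4.1.** *Let $(N,g_0)$ be closed of dimension $n\ge3$. Let $\Omega=N$, or let $N$ be the round sphere and $\Omega$ the complement of a closed set $Z$ of Hausdorff dimension less than $n-2$. If $g=\rho^2g_0$ has $\operatorname{Scal}_g\ge1$ on $\Omega$, then*
$$\int_{B(x,r)\cap\Omega}\rho^p\le C(N,g_0)\,r^{n-p}\qquad\text{for all }x\in N,\ 0<r\le1.$$

*Proof.* Let $\mathcal L=-\frac{4(n-1)}{n-2}\Delta+\operatorname{Scal}_{g_0}$ be the conformal Laplacian, and put $u=\rho^{(n-2)/2}=\rho^{p-2}$. On $\Omega$ we have
$$\mathcal Lu=\operatorname{Scal}_g\,\rho^p\ge\rho^p.\tag{4}$$

In the second case, stereographic projection turns $u$ into a positive superharmonic function on the complement of a closed polar set. Such a function extends superharmonically across that set [AG, Theorem 5.2.1]. Hence $u$ is integrable and $\mathcal Lu$ is a non-negative measure on the sphere. In both cases, then, (4) holds on $N$ in the sense of distributions, with $\rho$ extended by zero.

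Choose a cutoff $0\le\zeta\le1$ equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $|\nabla\zeta|^2+|\nabla^2\zeta|\le Cr^{-2}$. Then $|\mathcal L(\zeta^p)|\le Cr^{-2}\zeta^{p-2}$. Testing (4) against $\zeta^p$ shows that $I=\int(\rho\zeta)^p$ is finite, and Hölder's inequality gives
$$I\le Cr^{-2}\int(\rho\zeta)^{p-2}\le Cr^{-2}\,I^{1-2/p}\,r^{2n/p}.$$
Therefore $I\le Cr^{n-p}$. ∎

*Proof of Theorem 1.2.* Combine Lemma 4.1 with Corollary 3.3. ∎

For locally conformally flat manifolds we work in the universal cover, where the following theorem of Schoen and Yau lets us take $g_0$ to be round.

**Theorem 4.2** ([SY]; see also [LUY]). *Let $M^n$, $n\geq3$, be closed and locally conformally flat with positive scalar curvature. Its universal cover is conformally diffeomorphic to a domain $\Omega\subset S^n$ whose complement has Hausdorff dimension at most $(n-2)/2$. The deck group $\Gamma$ acts by Möbius transformations.*

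*Proof of Theorem 1.3.* Write the lifted metric on $\Omega$ as $g=\rho^2g_0$ with $g_0$ round. By Lemma 4.1, the identity $(\Omega,g_0)\to(\Omega,g)$ satisfies (2) with $E$ depending only on $n$. By Theorem 3.1 it is enough to show that $H_k(\Omega)\ne0$ for some $k\ge1$.

Regard $S^n$ as the boundary of the ball model of $\mathbb H^{n+1}$. Since $\Gamma$ acts properly discontinuously on $\Omega$, it does so on $X=\mathbb H^{n+1}\cup\Omega$. We claim that this action is cocompact. This is due to Izeki [Iz], and Lemma 4.1 gives a short proof.

Each $o\in\mathbb H^{n+1}$ determines the round metric
$$g_o=\left(\frac{1-|o|^2}{|x-o|^2}\right)^2g_0$$
on $S^n$. Write $g=\rho_o^2g_o$. Lemma 4.1 applies to every $g_o$ with the same constant. So there is $C(n)$ such that for each $o$ some $x\in\Omega$ has $\rho_o(x)\le C(n)$.

For fixed $x\in\Omega$, the set
$$H_x=\{o:\rho_o(x)\le C(n)\}\cup\{x\}$$
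is a closed Euclidean ball tangent to $S^n$ at $x$. These balls depend continuously and $\Gamma$-equivariantly on $x$, and they cover $X$. Let $x$ range over a compact subset of $\Omega$ whose translates cover $\Omega$. The union of the corresponding $H_x$ is a compact subset of $X$ whose translates cover $X$. This proves the claim.

By Selberg's lemma, $\Gamma$ has a torsion-free, orientation preserving subgroup $\Gamma'$ of finite index. Then $W=X/\Gamma'$ is a compact oriented manifold with boundary $M'=\Omega/\Gamma'$.

Suppose that $\Omega$ had no homology in positive degrees. Since $X$ is contractible, the inclusion $\Omega\to X$ would be a homology equivalence. The Cartan–Leray spectral sequence would then make $M'\to W$ a homology equivalence. This is impossible, because $[M']\neq0$ bounds in $W$. ∎

## 5. Appendix

*Proof of Lemma 2.4.* We choose $P$ so that $d\omega_0$ is divisible by a high power of $e^2-e$. We then show that sufficiently divisible cycles are boundaries, and that each application of $d$ loses only one order of divisibility.

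**A basis.** Let $T\subset U$ be the unital subalgebra generated by $e$ and $h$. Put
$$x=e^2-e,\qquad y=eh-he,\qquad X=\operatorname{span}(x,h,y).$$
Order monomials by weight, and then lexicographically with $e>h$. The leading monomials of $x,h,y$ are $ee,h,eh$. Reading from the left, every monomial splits uniquely into these three blocks, with at most one $e$ left over.

By triangularity, the products
$$x_1\cdots x_i\,\epsilon,\qquad i\geq0,\quad x_1,\dots,x_i\in\{x,h,y\},\quad\epsilon\in\{1,e\},$$
form a basis of $T$. Give each product the weight of its leading monomial. The products of weight at most $w$ then span the same space as the monomials of weight at most $w$.

Let $T_i$ be spanned by the products with exactly $i$ factors from $\{x,h,y\}$. We have $\partial h=x$ and $\partial x=\partial y=0$. Thus $T_i$ is the complex $X^{\otimes i}\otimes\operatorname{span}(1,e)$, and $\partial$ preserves the weights just assigned. The homology of $X$ is spanned by $y$, in chain degree $1$. By the Künneth formula:

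$(*)$ *The complex $T_{i_1}\otimes\dots\otimes T_{i_j}$, and each of its weight components, has homology only in chain degree $i_1+\dots+i_j$.*

The space $I=XT$ is the kernel of the homomorphism $T\to\mathbb R[e]/(e^2-e)$ sending $h$ to $0$. It is therefore a two-sided ideal. By induction its powers are
$$I^m=X^mT=\bigoplus_{i\ge m}T_i.$$

**A filtration.** For $j\ge1$, let $U^j$ be the part of $U$ of form degree $j$. Let $B_j$ be its quotient by graded commutators with elements of $T$. As a vector space,
$$B_j=(\operatorname{span}(de,dh)\otimes T)^{\otimes j},$$
spanned by expressions $v_1z_1\cdots v_jz_j$ with $v_s\in\{de,dh\}$ and $z_s\in T$. The differential $\partial$ descends to $B_j$ and commutes with the signed cyclic rotation of the $j$ blocks. The quotient by this rotation is the part of $U_\natural$ of form degree $j$.

Let $B_j^m$ consist of the elements of weight at most $4k+3$ in the span of the expressions with $z_s\in I^{m_s}$ and $\sum m_s\ge m$. It is invariant under rotation. It is also a subcomplex, because each power of $I$ is a two-sided ideal preserved by $\partial$, and $\partial$ does not increase weight. Let $F_j^m$ be its image in $U_\natural$. We claim:

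(a) $(F_j^m,\partial)$ has no homology in chain degrees less than $m$;

(b) $dF_j^m\subset F_{j+1}^{m-1}$ for $m\ge1$.

For (a), filter $B_j^m$ by the number of letters $dh$. On the graded pieces of this finite filtration, $\partial$ acts only on the factors $z_s$. Each graded piece is a direct sum of weight components of complexes $T_{i_1}\otimes\dots\otimes T_{i_j}$ with $\sum i_s\ge m$, shifted up in chain degree by the number of letters $dh$. By $(*)$ these have no homology below degree $m$, so neither does $B_j^m$. Averaging over rotations identifies $F_j^m$ with a direct summand of $B_j^m$. This proves (a).

For (b), apply $d$ to a product of $m_s$ elements of $I$. In each resulting term one factor has been differentiated. The other $m_s-1$ factors remain, on the two sides of the new letter $de$ or $dh$. Since $d$ preserves weight and annihilates $de$ and $dh$, this proves (b).

**The induction.** Define
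$$P(t)=\kappa\int_0^t(s^2-s)^{2k+1}\,ds,$$
with $\kappa$ chosen so that $P(1)=1$. This polynomial has degree $4k+3$. Put $\omega_0=P(e)$. In $U_\natural$ we have
$$d\omega_0=\kappa\,de\;x^{2k+1}\in F_1^{2k+1}.$$

Suppose that $\omega_0,\dots,\omega_q$ have been constructed for some $q\le k$, with $d\omega_q\in F_{q+1}^{2k+1-q}$. The element $d\omega_q$ is a $\partial$-cycle. For $q=0$ this holds because its chain degree is zero, and for $q>0$ because
$$\partial d\omega_q=-d\partial\omega_q=-d\,d\omega_{q-1}=0.$$
Its chain degree $q$ is less than $2k+1-q$. By (a) there is $\omega_{q+1}\in F_{q+1}^{2k+1-q}$ of chain degree $q+1$ with $\partial\omega_{q+1}=d\omega_q$. By (b), $d\omega_{q+1}\in F_{q+2}^{2k-q}$. This completes the induction. ∎
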